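\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}

\title{Spectral geometry of the Maxwell system in mean-convex domains}
\author{Claude}
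\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We estimate from both sides, with absolute constants, the spectrum of $\cM=\curl\curl$ on divergence-free fields in every mean-convex domain $\Omega\subset\R^3$, bounded or not and of any topology. The bottom of $\sigma(\cM)$ is comparable to the infimum of the first Dirichlet eigenvalues of the stable minimal surfaces in $\Omega$, and the bottom of $\sigma_e(\cM)$ to the same quantity at infinity. This yields necessary and sufficient geometric conditions for $\sigma_e(\cM)=\emptyset$ and for $\sigma_e(\cM)=[0,+\infty)$, and a domain monotonicity principle. We also show that the whole counting function of $\cM$ is comparable to that of scalar Dirichlet Laplacians on $\Omega$ and on the flat parts of its medial axis. In particular, it never exceeds $C(|\Omega|\la^{3/2}+|\p\Omega|\la)$.
\end{abstract}

\maketitle

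\section{Introduction}

A low frequency mode of the Dirichlet Laplacian needs room in three directions. An electromagnetic mode between perfectly conducting walls needs less: the electric field may cross an arbitrarily narrow gap and vary only along it. Inscribed balls therefore cannot decide whether the Maxwell spectrum is discrete. This paper identifies the objects that replace them when the boundary has nonnegative mean curvature.

Let $\Omega\subsetneq\R^3$ be a nonempty, locally Lipschitz open set. We denote by $\cM$ the selfadjoint operator in $H(\Div0,\Omega)$ associated with the form
\[
q_\cM[E]=\int_\Omega|\curl E|^2,\qquad E\in X_{N0}(\Omega)=H_0(\curl,\Omega)\cap H(\Div0,\Omega).
\]
Ferraresso and Marletta \cite{FM1} asked how the geometry of $\Omega$ at infinity determines the essential spectrum $\sigma_e(\cM)$. Among other results, they proved that $\sigma_e(\cM)=\emptyset$ in circular horns with eventually mean-convex boundary. In \cite[Section 4]{FM2} they single out lower bounds for $\inf\sigma(\cM)$ in non-convex domains as a difficult problem.

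We call $\Omega$ \emph{mean-convex} if $\p\Omega$ is of class $C^2$ and its principal curvatures (positive for a ball) satisfy $\kappa_1+\kappa_2\ge0$. We call it \emph{eventually mean-convex} if this holds outside a bounded set. No bound on the curvatures, the thickness or the topology is assumed.

By a \emph{film} in an open set $U$ we mean a two-sided minimal surface $\Sigma$ immersed in $U$, not necessarily complete, which is stable:
\begin{equation}\label{eq:stable}
\int_\Sigma|\mathrm{II}|^2\psi^2\le\int_\Sigma|\nabla_\Sigma\psi|^2,\qquad\psi\in C_c^\infty(\Sigma).
\end{equation}
Let $\la_1(\Sigma)$ be the infimum of $\int_\Sigma|\nabla_\Sigma\psi|^2/\int_\Sigma\psi^2$ over $C^\infty_c(\Sigma)\setminus\{0\}$. With $\inf\emptyset=+\infty$, define
\[
\Lambda(U)=\inf\{\la_1(\Sigma):\Sigma\text{ is a film in }U\},\qquad
\Lambda_\infty(\Omega)=\lim_{T\to+\infty}\Lambda\big(\Omega\setminus\overline{B(0,T)}\big).
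\]

\begin{theorem}\label{thm:films}
There is an absolute constant $C$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $\Omega$ is mean-convex, then $C^{-1}\Lambda(\Omega)\le\inf\sigma(\cM)\le C\Lambda(\Omega)$.
\item If $\Omega$ is eventually mean-convex, then $C^{-1}\Lambda_\infty(\Omega)\le\inf\sigma_e(\cM)\le C\Lambda_\infty(\Omega)$. Moreover,
\[
\sigma_e(\cM)=\emptyset\iff\Lambda_\infty(\Omega)=+\infty,\qquad
\sigma_e(\cM)=[0,+\infty)\iff\Lambda_\infty(\Omega)=0 .
\]
\end{enumerate}
\end{theorem}

Both $\Lambda$ and $\Lambda_\infty$ decrease when the domain grows. Hence, among mean-convex domains, so do $\inf\sigma(\cM)$ and $\inf\sigma_e(\cM)$, up to the factor $C^2$. In particular, discreteness of the spectrum passes to mean-convex subdomains.

Our second result concerns the entire spectrum. For $p\in\Omega$ let $d(p)=\dist(p,\p\Omega)$, and let
\[
\Pi(p)=\{n\in\mathbb S^2:p+d(p)n\in\p\Omega\}
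\]
be the set of directions of the nearest boundary points. Fix $\eps=10^{-3}$. For $e\in\mathbb S^2$, the \emph{skeleton across $e$} is
\[
S_e=\{p\in\Omega:\Pi(p)\subset B(e,\eps)\cup B(-e,\eps),\ \text{and $\Pi(p)$ meets both balls}\}.
\]
This is the part of the medial axis lying between two walls almost orthogonal to $e$. It is a Lipschitz surface, possibly empty or many-sheeted, which projects locally homeomorphically to $e^\perp$. We give it the flat metric induced by this projection.

Let $N_\cM(\la)$, $N_D(\la)$ and $N_e(\la)$ be the ranks, possibly infinite, of the spectral projections on $[0,\la)$ of $\cM$, of the Dirichlet Laplacian in $\Omega$, and of the Dirichlet Laplacian on $S_e$. Fix once and for all a finite $\eps/4$-net $\cE$ of $\mathbb S^2$.

\begin{theorem}\label{thm:count}
There is an absolute constant $C$ such that, for every mean-convex $\Omega$ and every $\la>0$,
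\[
C^{-1}N_*(\la/C)\le N_\cM(\la)\le3N_*(C\la),\qquad\text{where}\quad N_*=N_D+\sum_{e\in\cE}N_e .
\]
\end{theorem}

\begin{corollary}\label{cor:BLY}
For every mean-convex $\Omega$ and every $\la>0$,
\[
N_\cM(\la)\le C\big(|\Omega|\,\la^{3/2}+|\p\Omega|\,\la\big).
\]
\end{corollary}

The mechanism is the following. A function $\psi$ on $S_e$ defines a voltage $\sqrt d\,\psi$ between the two walls, and hence a field crossing the gap. This is a two-dimensional counterpart of the lifting used for perforated horns in \cite{FM1}. Mean-convexity gives a Hardy inequality on the skeleton which absorbs the weight $\sqrt d$. Conversely, a field of small energy is almost parallel to $\nabla d$, and this forces its mass into regions that are either thick or close to parallel-plate capacitors. Films are obtained from the skeleton by Perron's method. The reverse passage is more delicate, because a film may have many sheets and small holes, and may cling to one wall. We show that a film of low frequency forces \emph{both} walls to be flat around most of its mass.

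The article is organized as follows. Section \ref{sec:survey} reviews earlier work, and Section \ref{sec:prelim} collects the functional tools. Section \ref{sec:skel} describes the skeleton. Sections \ref{sec:lift} and \ref{sec:reduce} prove Theorem \ref{thm:count} and Corollary \ref{cor:BLY}. Section \ref{sec:film} compares the skeleton with films. Section \ref{sec:final} contains the proof of Theorem \ref{thm:films} and some examples.

\section{A survey of geometric bounds for the Laplacian and for Maxwell}\label{sec:survey}

\subsection{The Dirichlet case}
In a general open set, discreteness of the Dirichlet spectrum is characterised by Molchanov's criterion \cite{Mo}. Maz'ya and Shubin \cite{MS} estimated the bottom of the spectrum from both sides by a capacitary inradius. In a mean-convex domain no capacity is needed. Hardy's inequality holds there with the half-space constant \cite{LLL}, so the bottom of the spectrum lies between $1/(4R^2)$ and $\pi^2/R^2$, where $R=\sup d$.

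\subsection{The Maxwell case}
For bounded convex domains, Savo \cite{Sa} showed that the first eigenvalue is comparable to $D_2^{-2}$, where $D_2$ is the second axis of the John ellipsoid; see also \cite{Pa,HMPS}. Pauly and Waurick \cite{PW} characterised the existence of a spectral gap in bilipschitz images of unbounded cuboids. Lower bounds for convex domains with holes are given in \cite{CN}. On closed manifolds, \cite{BC} gives a Cheeger-type bound for coexact $1$-forms, which depends on curvature and diameter.

Rohleder \cite{Ro} bounded Maxwell eigenvalues from above by Dirichlet eigenvalues in bounded Lipschitz domains, and \cite{FM2} treats the least spectral point in arbitrary open sets. The closest precursor of Theorem \ref{thm:count} is due to Ferraresso and Provenzano \cite{FP}: in a layer of constant thickness about a fixed smooth surface with boundary, the Maxwell eigenvalues tend to the Dirichlet eigenvalues of the surface as the thickness tends to zero. In our setting neither a surface nor a small parameter is given.

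Several geometric ingredients have a history of their own. Measuring a domain by its stable minimal surfaces goes back to Schoen and Yau \cite{SY}. Pruning the medial axis by an angle condition comes from computational geometry \cite{FLM}. Lemma \ref{lem:hardyS} is related to the differential inequalities for the inscribed radius of Andrews \cite{An} and Brendle \cite{Br}.

\begin{table}[h]
\centering\small
\begin{tabular}{@{}lcc@{}}
\toprule
 & $-\Delta^{\rm dir}$ & $\cM$ (Thm.~\ref{thm:films})\\
\midrule
$\inf\sigma$ is comparable to & $(\sup d)^{-2}$ & $\Lambda(\Omega)$\\
$\sigma_e=\emptyset$ if and only if & $d\to0$ at infinity & $\Lambda_\infty(\Omega)=+\infty$\\
$\sigma_e=[0,+\infty)$ if and only if & $\sup d=+\infty$ & $\Lambda_\infty(\Omega)=0$\\
\bottomrule
\end{tabular}
\caption{The Dirichlet Laplacian and Maxwell in mean-convex domains.}
\end{table}

\section{Preliminaries and notation}\label{sec:prelim}

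Until Section \ref{sec:final}, $\Omega$ is mean-convex, with outer normal $\nu$. The letters $C,c$ denote positive absolute constants, and $\norm\cdot$ is the norm of $L^2(\Omega)$. We fix the cut-off function $\zeta$ which equals $1$ on $[0,\frac12]$, vanishes on $[1,+\infty]$, and is affine in between. We shall use that $|n\times n'|$, for unit vectors $n,n'$, satisfies the triangle inequality: it is the norm of the difference of the projections onto $\R n$ and $\R n'$.

\subsection{Function spaces and operators}
The space $H_0(\curl,\Omega)$ is the closure of $C_c^\infty(\Omega)^3$ in the graph norm of $\curl$, and $X_N(\Omega)$ consists of its elements with divergence in $L^2$. The space $H(\Div0,\Omega)$ is the orthogonal complement of $\nabla C_c^\infty(\Omega)$ in $L^2(\Omega)^3$, and $P$ is the orthogonal projection onto it. For $E\in H_0(\curl,\Omega)$,
\begin{equation}\label{eq:P}
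PE\in X_{N0}(\Omega),\qquad\curl PE=\curl E,\qquad\norm{PE}=\inf_{\xi\in C_c^\infty(\Omega)}\norm{E-\nabla\xi}.
\end{equation}
Let $\cD$ be the space of fields in $C^1(\overline\Omega)^3$ with bounded support and $\nu\times E=0$ on $\p\Omega$. Fields are real unless stated otherwise.

\subsection{Gaffney and Hardy inequalities}
A field $E\in X_N(\Omega)$ with bounded support belongs to $H^1$ and satisfies the Reilly identity
\[
\norm{\nabla E}^2+\int_{\p\Omega}(\kappa_1+\kappa_2)|E|^2=\norm{\curl E}^2+\norm{\Div E}^2;
\]
see \cite[Thm.~2.12]{ABDG} and \cite[Thm.~3.1.1.1]{Gr}. Cutting off at infinity gives
\begin{equation}\label{eq:gaffney}
\norm{\nabla E}^2\le\norm{\curl E}^2+\norm{\Div E}^2,\qquad E\in X_N(\Omega).
\end{equation}
Moreover, $\cD$ is dense in $X_N(\Omega)$ for the $H^1$ norm. Indeed, near a boundary point extend $\nu$ to a $C^1$ unit field, and approximate separately $E\cdot\nu\in H^1$ and $E-(E\cdot\nu)\nu$, which has zero trace.

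For $q\in\p\Omega$ let $r(q)=\sup\{t:q-t\nu(q)\in\Omega,\ d(q-t\nu(q))=t\}$. The normal segments $\{q-t\nu(q):0<t<r(q)\}$ are disjoint and cover almost all of $\Omega$. Their points have a unique nearest boundary point, and $\nabla d=-\nu(q)$ along them. The volume element is $J\,dt\,d\sigma(q)$, where $J(q,t)=(1-t\kappa_1)(1-t\kappa_2)$ and both factors are positive. Since
\begin{equation}\label{eq:J}
\p_t\log J=-\sum_i\frac{\kappa_i}{1-t\kappa_i}\le-(\kappa_1+\kappa_2)\le0,
\end{equation}
$J$ is nonincreasing in $t$. It is thus a superposition of indicator functions of intervals $(0,s)$, so the one-dimensional Hardy inequality holds with weight $J$ (compare \cite{LLL}). We apply it to $t\mapsto E(q-t\nu(q))\times\nu(q)$, which vanishes at $t=0$, and obtain
\begin{equation}\label{eq:hardy}
\int_\Omega\frac{|E\times\nabla d|^2}{d^2}\le4\norm{\nabla E}^2,\qquad E\in\cD.
\end{equation}

\subsection{Spectral theory tools}
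By the min-max principle, each counting function is the supremum of the dimensions of the subspaces of a form core on which the Rayleigh quotient is less than $\la$. The next lemma combines the dimension count of \cite{Ro} with the summation over coordinate directions of \cite{FM2}.

\begin{lemma}\label{lem:dir}
$N_D(\la)\le N_\cM(2\la)$. In particular, $\inf\sigma(\cM)\le2\pi^2/(\sup d)^2$.
\end{lemma}
\begin{proof}
Let $F\subset C_c^\infty(\Omega)$ have dimension $k$, with Rayleigh quotient less than $\la$. Let $Q$ be the projection onto gradients in $L^2(\R^3)^3$. The Fourier transform gives $\sum_{i=1}^3\norm{Q(\varphi\mathbf e_i)}_{L^2(\R^3)}^2=\norm\varphi^2$. So the compression of $Q$ to the $3k$-dimensional space $F^3$ has trace $k$, and at least $k$ of its eigenvalues are at most $\frac12$. On the span of the corresponding eigenvectors, \eqref{eq:P} gives $\norm{PE}^2\ge\frac12\norm E^2$, while $\norm{\curl PE}^2\le\norm{\nabla E}^2<\la\norm E^2$ for $E\neq0$.
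\end{proof}

\section{The skeleton}\label{sec:skel}

Fix $e$ and write $p=(x,z)$, with $x\in e^\perp$ and $z=p\cdot e$. We call $e$ the vertical direction. For $p\in S_e$ set $\Pi_\pm(p)=\Pi(p)\cap B(\pm e,\eps)$. The gradient in $x$ of a function on $S_e$ is denoted by $\nabla'$, and integrals over $S_e$ are taken with respect to $dx$.

\subsection{Local structure}
Let $d_\pm(p)$ be the distance from $p$ to the set $\{q\in\p\Omega:\pm(q-p)\cdot e\ge|q-p|/2\}$.

\begin{lemma}\label{lem:struct}
\begin{enumerate}[label=(\roman*)]
\item If $p,p'\in S_e$ and $|p-p'|\le d(p)/2$, then $|z-z'|\le|x-x'|/2$. Hence $S_e\cap B(p_0,d(p_0)/5)$ is a $\frac12$-Lipschitz graph for every $p_0\in\Omega$, and the segments $\{p+te:|t|<d(p)/4\}$, $p\in S_e$, are pairwise disjoint.
\item Near each point of $S_e$, the functions $d_\pm$ are Lipschitz and superharmonic, with $|\nabla d_\pm|=1$ and $|\nabla d_\pm\pm e|<\eps$ a.e., and $S_e=\{d_+=d_-\}$. Hence $S_e$ is locally a graph over an open subset of $e^\perp$.
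\item For a.e.\ $p\in S_e$ and all $n_\pm\in\Pi_\pm(p)$, we have $|\nabla'd|\le|n_++n_-|<2\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Put $v=p'-p$. For $n\in\Pi(p)$,
\[
d(p')\le|d(p)n-v|\le d(p)-n\cdot v+\frac{|v|^2}{2d(p)} .
\]
Add the same inequality with $p$ and $p'$ exchanged, for $n'\in\Pi(p')$. As $d(p')\ge d(p)/2$, we get $(n-n')\cdot v\le\frac34|v|$. Choosing $n$ and $n'$ in opposite caps yields $2|z-z'|\le(\frac34+2\eps)|v|$, which implies the claim.

(ii) Let $p\to p_0\in S_e$. The points realising $d_\pm(p)$ accumulate only on $p_0+d(p_0)\Pi_\pm(p_0)$, and those realising $d(p)$ on the union of these two sets. So near $p_0$ we have $d=\min(d_+,d_-)$, and $d_\pm$ is the distance to a fixed compact piece of $\p\Omega$. It is attained at interior points $q=p+d_\pm(p)\nu(q)$ of that piece, with $|\nu(q)\mp e|<\eps$. This gives everything except superharmonicity.

Let $\tau_1,\tau_2$ be principal directions at $q$. Comparison with the point of $\p\Omega$ lying over $q+s\tau_i$ gives
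\[
d_\pm(p+s\tau_i)\le d_\pm(p)-\tfrac12\kappa_is^2+o(s^2),\qquad d_\pm(p+s\nu(q))\le d_\pm(p)-s.
\]
Hence $\Delta d_\pm\le0$ at points of twice differentiability. Distance functions are locally semiconcave, so the inequality holds in distributions.

(iii) For $n\in\Pi(p)$, the function $|p+d(p)n-\cdot\,|$ touches $d$ from above at $p$. At a.e.\ $p$, the derivative of $d|_{S_e}$ along a tangent vector $\tau$ therefore equals both $-n_+\cdot\tau$ and $-n_-\cdot\tau$. Take the average.
\end{proof}

A \emph{flat disc} is an open subset of $S_e$ that projects homeomorphically onto a disc. We write $\ell(p)$ for the supremum of the radii of the flat discs centred at $p$. Where it is finite, $|\nabla'\ell|\le1$.

\subsection{A trace inequality}
Let $\hat q=q-r(q)\nu(q)$ be the endpoint of the normal segment from $q$, and set $\Gamma_\pm=\{q\in\p\Omega:\hat q\in S_e,\ |\nu(q)\mp e|<\eps\}$.

\begin{lemma}\label{lem:trace}
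We have $|S_e|\le2|\p\Omega|$. Let $F\ge0$ on $S_e$ and $G\ge0$ on $\Omega$ be Borel functions such that $F(\hat q)\le\int_0^{r(q)}G(q-t\nu(q))\,dt$ for a.e.\ $q\in\Gamma_+$, or for a.e.\ $q\in\Gamma_-$. Then
\[
\int_{S_e}\frac{F^2}d\le2\int_\Omega G^2 .
\]
\end{lemma}
\begin{proof}
The map $q\mapsto\hat q$ sends $\Gamma_\pm$ onto $S_e$. Split $S_e$ into countably many Borel pieces, each contained in an entire $\frac12$-Lipschitz graph. If $|\nu(q)\mp e|<\eps$, the normal line at $q$ meets such a graph in a single point $q-t(q)\nu(q)$, and $t$ is locally Lipschitz. The differential of this map, followed by the projection onto $\nu(q)^\perp$, has determinant $J(q,t(q))$. On planes of slope at most $\frac12$, that projection shrinks areas by a factor less than $2$. The area formula thus gives, for Borel $f\ge0$,
\[
\int_{S_e}f\le2\int_{\Gamma_\pm}f(\hat q)J(q,r(q))\,d\sigma(q).
\]
The choice $f=1$ proves the first claim. For the second, take $f=F^2/d$. The Cauchy--Schwarz inequality and \eqref{eq:J} give $f(\hat q)J(q,r(q))\le\int_0^{r(q)}G^2J\,dt$.
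\end{proof}

For $E\in\cD$ the lemma applies to $F_\pm(p)=\min_{n\in\Pi_\pm(p)}|E(p)\times n|$ and $G=|\nabla E|$. Since $|n_++n_-|\le2|n_+\times n_-|$, Lemma \ref{lem:struct}(iii) gives $|E||\nabla'd|\le2(F_++F_-)$. Hence
\begin{equation}\label{eq:fine}
\int_{S_e}|E|^2\frac{|\nabla'd|^2}d\le C\norm{\nabla E}^2,\qquad E\in\cD .
\end{equation}

\subsection{A Hardy inequality on the skeleton}
\begin{lemma}\label{lem:hardyS}
For every $\psi\in\Lip_c(S_e)$,
\[
\int_{S_e}\psi^2\frac{|\nabla'd|^2}{d^2}\le C\int_{S_e}|\nabla'\psi|^2 .
\]
\end{lemma}
\begin{proof}
Extend $\psi$ as a constant along short vertical segments, to a neighbourhood of its support in which Lemma \ref{lem:struct}(ii) holds. Put $u=(d_++d_-)/2$ and $v=(d_--d_+)/2$. Then $\Delta u\le0$, $|\nabla v-e|<\eps$, and
\[
4\nabla u\cdot\nabla v=|\nabla d_-|^2-|\nabla d_+|^2=0\quad\text{a.e.}
\]
For small $s>0$, test $\Delta u\le0$ with $\psi^2u^{-1}\zeta(|v|/s)$. By the last identity, the derivative of $\zeta$ does not contribute. The Cauchy--Schwarz inequality then gives
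\[
\int\psi^2\frac{|\nabla u|^2}{u^2}\,\zeta(|v|/s)\le4\int|\nabla\psi|^2\zeta(|v|/s)\le Cs\int_{S_e}|\nabla'\psi|^2 .
\]
Use the foot point in $S_e$ and the value of $v$ as bilipschitz coordinates, and write $u=U(\cdot,v)$. Then $|\nabla'U|\le2|\nabla u|$. So there are $v_k\to0$ such that the functions $U_k=U(\cdot,v_k)$ satisfy $\int_{S_e}\psi^2|\nabla'U_k|^2/U_k^2\le C\int_{S_e}|\nabla'\psi|^2$. They are uniformly Lipschitz and converge uniformly to $d$ near $\supp\psi$. Weak lower semicontinuity concludes the proof.
\end{proof}

\section{Maxwell fields generated by the skeleton}\label{sec:lift}

\begin{prop}\label{prop:lift}
There is a linear map sending $\psi\in\Lip_c(S_e)$ to a compactly supported field $E\in H_0(\curl,\Omega)$ such that
\[
\norm E^2\le C\int_{S_e}\psi^2,\qquad\norm{\curl E}^2\le C\int_{S_e}|\nabla'\psi|^2 .
\]
If $d\le\tau$ on $\supp\psi$, then moreover
\[
\int_{S_e}\psi^2\le C\norm{PE}^2+C\tau^2\int_{S_e}|\nabla'\psi|^2 .
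\]
\end{prop}
\begin{proof}
Let $V=\sqrt d\,\psi$. By Lemma \ref{lem:hardyS},
\begin{equation}\label{eq:V}
\int_{S_e}\frac{|\nabla'V|^2}d\le C\int_{S_e}|\nabla'\psi|^2 .
\end{equation}
Let $\mathcal T=\{p+te:p\in S_e,\ |t|<d(p)/4\}$, an open set. By Lemma \ref{lem:struct}(i), we may define on it $V(p+te)=V(p)$ and $s(p+te)=4t/d(p)$. Note that $|\nabla s|\le C/d(p)$. Let $\chi$ be the truncation of $s$ to $[-\frac12,\frac12]$, and set $E=V\nabla\chi$, extended by zero. This field has compact support in $\mathcal T$, and $\curl E=\nabla V\times\nabla\chi$. Integration along the vertical segments and \eqref{eq:V} give the first two bounds.

Let $\xi\in C_c^\infty(\Omega)$, and put $w=V(\chi-\frac12\operatorname{sgn}s)-\xi$, the first term being extended by zero. In $\Omega\setminus S_e$,
\[
|\nabla w|\le G:=|E-\nabla\xi|+|\nabla V|\mathbf 1_{\mathcal T}.
\]
The open normal segment from $q\in\Gamma_\pm$ does not meet $S_e$, and it reaches $\hat q$ from the side $\pm s>0$. Along it, $w$ goes from $0$ to $\mp\frac12V(\hat q)-\xi(\hat q)$. Lemma \ref{lem:trace} thus applies to both functions $|\frac12V\pm\xi|$, and we obtain
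\[
\int_{S_e}\psi^2=\int_{S_e}\frac{V^2}d\le C\norm{E-\nabla\xi}^2+C\int_{S_e}d\,|\nabla'V|^2 .
\]
Take the infimum over $\xi$, and use \eqref{eq:P} and \eqref{eq:V}.
\end{proof}

\begin{corollary}\label{cor:lower}
$N_e(\la)\le2N_\cM(C\la)$ for all $e\in\mathbb S^2$ and $\la>0$.
\end{corollary}
\begin{proof}
Let $\psi\ne0$ range over a subspace of $\Lip_c(S_e)$ with Rayleigh quotient less than $\la$. Put $\tau=c_0\la^{-1/2}$, $\psi_1=\zeta(d/\tau)\psi$ and $\psi_2=\psi-\psi_1$. Since $|\nabla'\zeta(d/\tau)|\le2|\nabla'd|/d$, Lemma \ref{lem:hardyS} gives $\int|\nabla'\psi_i|^2\le C\la\int\psi^2$, with $C$ independent of $c_0$.

Let $E$ be the field associated with $\psi_1$. As $d\ge\tau/2$ on $\supp\psi_2$, the formula $\varphi(p+te)=\tau^{-1/2}\psi_2(p)\zeta(10|t|/\tau)$ defines $\varphi\in\Lip_c(\mathcal T)$. For a sufficiently small absolute $c_0$, Proposition \ref{prop:lift} yields
\[
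\norm{PE}^2+\norm\varphi^2\ge c\int_{S_e}\psi^2,\qquad\norm{\curl PE}^2+\norm{\nabla\varphi}^2\le C\la\int_{S_e}\psi^2 .
\]
The map $\psi\mapsto(PE,\varphi)$ is linear, so $N_e(\la)\le N_\cM(C\la)+N_D(C\la)$. Lemma \ref{lem:dir} concludes the proof.
\end{proof}

\section{Reduction of a Maxwell field to the skeleton}\label{sec:reduce}

The aim of this section is the following converse of Proposition \ref{prop:lift}.

\begin{prop}\label{prop:reduce}
For each $e\in\cE$ there is a linear map sending $E\in\cD$ to $\Psi_e\in\Lip_c(S_e)^3$, such that $\ell\ge d/30$ on $\supp\Psi_e$ and, for every $\tau>0$,
\begin{gather}
\int_{S_e}|\nabla'\Psi_e|^2\le C\norm{\nabla E}^2,\label{eq:red1}\\
\norm E^2\le C\sum_{e\in\cE}\int_{S_e}|\Psi_e|^2+C\int_{\{d>\tau/2\}}|E|^2+C\tau^2\norm{\nabla E}^2.\label{eq:red2}
\end{gather}
\end{prop}

The proof takes the next four subsections.

\subsection{Step 1: Whitney balls}
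Choose a maximal family of points $p_j\in\Omega$ for which the balls $B(p_j,d_j/100)$ are disjoint, where $d_j=d(p_j)$. Then the balls $B(p_j,d_j/40)$ cover $\Omega$. Let $B_j\subset B_j'\subset B_j^*$ be the balls centred at $p_j$ with radii $d_j/20$, $d_j/5$ and $3d_j/4$. The $B_j^*$ have bounded overlap. Fix a smooth partition of unity $(\theta_j)_j$ with $\supp\theta_j\subset B_j$ and $|\nabla\theta_j|\le C/d_j$. Write $j\sim k$ if $B_j'\cap B_k'\ne\emptyset$.

Let $\omega_j$ minimise the mean of $|\omega\times\nabla d|^2$ over $B_j^*$ among unit vectors $\omega$, and call the minimum $\beta_j^2$. Neither depends on $E$. Let $E_j$ be the mean of $E$ over $B_j^*$, and put
\[
I_j=\int_{B_j^*}\Big(|\nabla E|^2+\frac{|E\times\nabla d|^2}{d^2}\Big).
\]
By \eqref{eq:hardy}, $\sum_jI_j\le C\norm{\nabla E}^2$. The Poincar\'e inequality gives
\begin{equation}\label{eq:poinc}
\int_{B_j^*}|E-E_j|^2\le Cd_j^2I_j,\qquad d_j|E_j-E_k|^2\le C(I_j+I_k)\quad(j\sim k).
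\end{equation}
Hence $\int_{B_j^*}|E_j\times\nabla d|^2\le Cd_j^2I_j$. The minimality of $\beta_j$ and the inequality $|E_j\times\omega_j|\le|E_j\times\nabla d|+|E_j||\omega_j\times\nabla d|$ now yield
\begin{equation}\label{eq:axis}
d_j\beta_j^2|E_j|^2+d_j|E_j\times\omega_j|^2\le CI_j .
\end{equation}

\subsection{Step 2: flat balls}
Let $\delta\in(0,\eps/8]$ be an absolute constant, to be fixed in Step 4. We call $j$ \emph{flat} if, for all $p\in B_j'$, every $n\in\Pi(p)$ lies within $\delta$ of $\omega_j$ or $-\omega_j$. We claim that
\begin{equation}\label{eq:nonflat}
d_j|E_j|^2\le CI_j\qquad\text{if $j$ is not flat.}
\end{equation}
Let $p\in B_j'$, $n\in\Pi(p)$ and $0<s\le\frac15$. The ball of radius $s\,d(p)$ about $p+\frac14d(p)n$ lies in $B_j^*$. For $p'$ in this ball we have $|d(p')-\frac34d(p)|\le s\,d(p)$. If $n'\in\Pi(p')$, the boundary point $p'+d(p')n'$ is at distance at least $d(p)$ from $p$. Hence
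\[
1-2s\le|\tfrac14n+\tfrac34n'|=\big(1-\tfrac3{16}|n-n'|^2\big)^{1/2},
\]
and $|n-n'|\le5\sqrt s$. Since $\nabla d(p')=-n'$ a.e., averaging over $p'$ gives $|n\times\omega_j|\le5\sqrt s+Cs^{-3/2}\beta_j$. Thus $j$ is flat whenever $\beta_j$ is below a constant depending only on $\delta$, and \eqref{eq:nonflat} follows from \eqref{eq:axis}.

Suppose that $j$ is flat and $\dist(e,\{\pm\omega_j\})\le\frac34\eps$. Then all directions at points of $B_j'$ lie within $\frac78\eps$ of $\pm e$. Since $\Pi$ has closed graph, $S_e\cap B_j'$ is relatively closed in $B_j'$. By Lemma \ref{lem:struct}, it is a $\frac12$-Lipschitz graph over an open set. Consequently,
\begin{equation}\label{eq:disc}
\text{each $p\in S_e\cap\overline{B_j}$ is the centre of a flat disc of radius $d_j/20$ inside $B_j'$.}
\end{equation}

\subsection{Step 3: the functions $\Psi_e$}
Fix $e\in\cE$. Put $a_j=\zeta\big(2\dist(e,\{\pm\omega_j\})/\eps\big)$ if $j$ is flat, and $a_j=0$ otherwise. On $S_e$ define
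\[
W_e=\sum_j\theta_ja_jE_j,\qquad\Psi_e=\sqrt d\,W_e .
\]
On bounded sets $S_e$ stays away from the $C^2$ boundary, so only finitely many terms are nonzero. By Step 2, $\Psi_e$ has compact support in $S_e$, and $\ell\ge d/30$ there.

We next show that
\begin{equation}\label{eq:diff}
d_j|a_jE_j-a_kE_k|^2\le C(I_j+I_k),\qquad j\sim k .
\end{equation}
If one of the indices is not flat, this follows from \eqref{eq:poinc} and \eqref{eq:nonflat}. If both are flat, then
\[
|a_j-a_k||E_j|\le C|\omega_j\times\omega_k||E_j|\le C\big(|E_j\times\omega_j|+|E_k\times\omega_k|+|E_j-E_k|\big),
\]
and we use \eqref{eq:poinc} and \eqref{eq:axis}.

On $S_e\cap B_j$, which has area at most $Cd_j^2$, we have $\nabla'W_e=\sum_k\nabla'\theta_k\otimes(a_kE_k-a_jE_j)$. So \eqref{eq:diff} gives $\int_{S_e}d\,|\nabla'W_e|^2\le C\norm{\nabla E}^2$.

The one-dimensional trace inequality on vertical segments, together with \eqref{eq:poinc}, gives $\int_{S_e\cap B_j}|E-E_j|^2\le Cd_jI_j$. As $|W_e|\le|E|+\sum_j\theta_j|E-E_j|$, we deduce from \eqref{eq:fine} that
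\[
\int_{S_e}|W_e|^2\frac{|\nabla'd|^2}d\le C\norm{\nabla E}^2 .
\]
These two estimates prove \eqref{eq:red1}.

\subsection{Step 4: the mass estimate}
We call a flat $j$ \emph{one-sided} if all directions at all points of $B_j$ are near the same one of $\pm\omega_j$. In that case there is a unit vector $m_j$ with $|\nabla d-m_j|\le\delta$ a.e.\ in $B_j$. For all other $j$ put $m_j=0$, and let $\Omega_1$ be the union of the corresponding balls $B_j$.

The field $Y=\sum_j\theta_jm_j$ satisfies $|Y|\le1$ and $d|\nabla Y|\le C$. Outside $\Omega_1$ we have $Y\cdot\nabla d\ge1-\delta$ and
\[
d\,|\Div Y|=d\,\Big|\sum_j\nabla\theta_j\cdot(m_j-\nabla d)\Big|\le C_1\delta,
\]
where $C_1$ does not depend on $\delta$. Fix $\delta$ so that $(1+C_1)\delta\le\frac12$.

The Lipschitz field $\zeta(d/\tau)\,d\,|E|^2Y$ has bounded support and vanishes on $\p\Omega$, so its divergence has integral zero. Thus
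\[
\int_\Omega\zeta(d/\tau)|E|^2\big(Y\cdot\nabla d+d\Div Y\big)\le2\int_{\{d>\tau/2\}}|E|^2+2\tau\norm E\norm{\nabla E},
\]
and therefore
\begin{equation}\label{eq:mass}
\norm E^2\le C\int_{\Omega_1\cap\{d<\tau\}}|E|^2+C\int_{\{d>\tau/2\}}|E|^2+C\tau^2\norm{\nabla E}^2 .
\end{equation}

Consider $j$, not one-sided, for which $B_j$ meets $\{d<\tau\}$. Then $d_j\le2\tau$, and by \eqref{eq:poinc},
\[
\int_{B_j}|E|^2\le Cd_j^3|E_j|^2+C\tau^2I_j .
\]
If $j$ is not flat, the right-hand side is at most $C\tau^2I_j$, by \eqref{eq:nonflat}.

If $j$ is flat, choose $e\in\cE$ within $\eps/4$ of $\omega_j$, so that $a_j=1$. The points having a direction near $\omega_j$ and those having a direction near $-\omega_j$ form two nonempty, relatively closed sets covering $B_j$. These sets must intersect, so $S_e\cap B_j\ne\emptyset$. On the disc provided by \eqref{eq:disc}, inequality \eqref{eq:diff} gives $d_j|W_e-E_j|^2\le C\sum_{k\sim j}I_k$. Hence
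\[
d_j^3|E_j|^2\le C\int_{S_e\cap B_j'}|\Psi_e|^2+C\tau^2\sum_{k\sim j}I_k .
\]
Summing over $j$ and using \eqref{eq:mass}, we obtain \eqref{eq:red2}. This proves Proposition \ref{prop:reduce}.

\subsection{Step 5: the counting function}
\begin{proof}[Proof of Theorem \ref{thm:count}]
The first inequality follows from Lemma \ref{lem:dir} and Corollary \ref{cor:lower}.

Let $k\le N_\cM(\la)$ be finite. By \eqref{eq:gaffney} and density, $\cD$ has a $k$-dimensional subspace whose nonzero elements satisfy $\norm{\nabla E}^2<\la\norm E^2$. Put $\tau=c_0\la^{-1/2}$ and $\Phi=(1-\zeta(2d/\tau))E\in H^1_0(\Omega)^3$. For small $c_0$, Proposition \ref{prop:reduce} gives
\[
\norm\Phi^2+\sum_{e\in\cE}\int_{S_e}|\Psi_e|^2\ge c\norm E^2,\qquad
\norm{\nabla\Phi}^2+\sum_{e\in\cE}\int_{S_e}|\nabla'\Psi_e|^2\le C\la\norm E^2 .
\]
The map $E\mapsto(\Phi,(\Psi_e)_e)$ is linear, so $k\le3N_*(C\la)$.
\end{proof}

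\begin{proof}[Proof of Corollary \ref{cor:BLY}]
A smooth compact region of the flat surface $S_e$ has area $\oint x_1\,dx_2$, which is at most the square of its perimeter. By the coarea formula, $\norm\psi_{L^2}\le\norm{\nabla'\psi}_{L^1}$ on $\Lip_c(S_e)$. Applying this to $\psi^2$ and using H\"older's inequality, we get the Nash inequality $\norm\psi_{L^2}^2\le2\norm\psi_{L^1}\norm{\nabla'\psi}_{L^2}$. The Dirichlet heat kernel of $S_e$ is therefore at most $C/t$ \cite[Section 2.4]{Da}. Taking its trace at $t=1/\la$ gives $N_e(\la)\le C|S_e|\la$. In the same way, $N_D(\la)\le C|\Omega|\la^{3/2}$. Now apply Lemma \ref{lem:trace} and Theorem \ref{thm:count}.
\end{proof}

\section{Films and the skeleton}\label{sec:film}

Write the minimal surface equation as $\Div A(\nabla'w)=0$, where $A(\xi)=\xi/\sqrt{1+|\xi|^2}$. Sub- and supersolutions are meant in the viscosity sense. Comparison of mean curvatures gives the usual barrier principle:
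\begin{itemize}
\item[(B)] if the graph of a smooth function $\phi$ passes through $q\in\p\Omega$, and near $q$ the region below it lies in $\Omega$, then $\Div A(\nabla'\phi)\le0$ at $x(q)$.
\end{itemize}
We also use two classical facts \cite[Chapter 16]{GT}. The Dirichlet problem on a disc is solvable for continuous data. A solution with oscillation at most $Ks$ on a disc of radius $s$ has gradient at most $C(K)$ at the centre.

\subsection{From the skeleton to a film}
\begin{prop}\label{prop:tofilm}
If $\psi\in\Lip_c(S_e)$ and $\ell\ge d/30$ on $\supp\psi$, then
\[
\Lambda(\Omega)\int_{S_e}\psi^2\le C\int_{S_e}|\nabla'\psi|^2 .
\]
\end{prop}
\begin{proof}
For $p=(x,z)\in S_e$ define
\[
g(p)=\min\{z(q)+|x(q)-x|:\ q\notin\Omega,\ |x(q)-x|\le d(p)/2,\ z(q)\ge z\}.
\]
A nearest point in the upper cap shows that $g(p)\le z+(1+\eps)d(p)$. Since $B(p,d(p))\subset\Omega$, any competitor gives at least $z+d(p)+\frac12|x(q)-x|$. Thus $g(p)\ge z+d(p)$, and the last two constraints hold strictly at the minimisers, locally uniformly in $p$. In particular $g$ is locally Lipschitz.

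If $\phi$ touches $g$ from below at $p$ and $q$ is a minimiser, then the translate of the graph of $\phi$ that carries $(x,g(p))$ to $q$ is as in (B). So $g$ is a supersolution. Symmetrically, we get a subsolution $f$ with $d\le z-f\le(1+\eps)d$. By construction, the open vertical segment through $p$ between the heights $f(p)$ and $g(p)$ lies in $\Omega$.

Let $X\Subset S_e$ be the union of the flat discs of radius $d(p)/60$ centred at the points $p\in\supp\psi$, and let $0<t_0<\inf_Xd$. Perron's method only requires local solvability, comparison and the interior estimate. It gives a smooth solution $w$ on $X$ with $f+t_0\le w\le g-t_0$. The map $p\mapsto(x(p),w(p))$ is a minimal immersion of $X$ in $\Omega$. It is stable, since the vertical component of its normal is a positive Jacobi field.

Finally, $|w-z|\le2d$, so the interior estimate gives $|\nabla'w|\le C$ on $\supp\psi$. The metric of the film is therefore comparable to the flat one there, and $\psi$ is the required test function.
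\end{proof}

\subsection{From a film to the skeleton}
\begin{prop}\label{prop:fromfilm}
Assume that $d\le R<+\infty$ in $\Omega$. Let $\Sigma$ be a film in $\Omega$ and $\psi\in C_c^\infty(\Sigma)$. There exist $e\in\mathbb S^2$ and $\Psi\in\Lip_c(S_e)$ such that
\[
\int_{S_e}|\nabla'\Psi|^2\le C\int_\Sigma|\nabla_\Sigma\psi|^2,\qquad
\int_\Sigma\psi^2\le C\int_{S_e}\Psi^2+CR^2\int_\Sigma|\nabla_\Sigma\psi|^2 .
\]
\end{prop}
\begin{proof}
We may assume $\psi\neq0$. Let $\eta>0$ be a small absolute constant, determined in Steps 4 and 5. The constants $C,c$ may depend on $\eta$, but those implied by $O(\cdot)$ do not.

\smallskip
\noindent\textbf{Step 1: reduction to small slope.}
Choose finitely many smooth functions $\chi_i$ on $\mathbb S^2$, supported in caps of radius $\eta/2$, with $\sum\chi_i^2=1$. By \eqref{eq:stable}, each function $\chi_i(\nu_\Sigma)\psi$ has Dirichlet integral at most $C\int_\Sigma|\nabla_\Sigma\psi|^2$. One of them carries a fixed fraction of $\int_\Sigma\psi^2$. We replace $\psi$ by it, and let $e$ be the centre of its cap.

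Now $\psi$ has compact support in a surface $X$, on which the horizontal projection $x:X\to e^\perp$ is a local diffeomorphism. We give $X$ the flat metric. The height $w$ of the film solves the minimal surface equation on $X$, with $|\nabla'w|\le\eta$. Put $I=\int_X|\nabla'\psi|^2>0$.

\smallskip
\noindent\textbf{Step 2: a Hardy inequality for the two gaps.}
For $y\in X$ let $g(y)$ be the height at which the upward vertical ray from $(x(y),w(y))$ first leaves $\Omega$, truncated at $w(y)+4R$. Define $f(y)\ge w(y)-4R$ symmetrically. By (B), $g$ is a lower semicontinuous supersolution.

Near $\supp\psi$ and for large $k$, consider the inf-convolutions $g_k(y)=\inf_{y'}\big(g(y')+k|y-y'|^2\big)$, where $y'$ ranges over a flat disc of small fixed radius about $y$. They are semiconcave supersolutions and they increase to $g$. The differences $g_k-w$ have a positive lower bound independent of $k$. Mollification and Fatou's lemma show that $\Div A(\nabla'g_k)\le0$ in distributions. Define $f_k$ symmetrically, and put
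\[
a=g_k-w,\qquad b=w-f_k,\qquad h=a+b\le8R,\qquad m=\tfrac12(g_k+f_k).
\]
By dominated convergence, we may fix $k$ so that
\begin{equation}\label{eq:approx}
\int_{\{g-f>(1+\eta)h\}}\frac{\psi^2}{h^2}\le I .
\end{equation}
Let $H(t)=\min(t^2,t)$. The vector $Z=A(\nabla'w+\nabla'a)-A(\nabla'w)$ satisfies
\[
\Div Z\le0,\qquad Z\cdot\nabla'a\ge cH(|\nabla'a|),\qquad|Z|^2\le4H(|\nabla'a|).
\]
Testing with $\psi^2/a$ gives $\int_X\psi^2H(|\nabla'a|)/a^2\le CI$. The same holds for $b$. With $\gamma=|\nabla'a|+|\nabla'b|$, we conclude that
\begin{equation}\label{eq:cost}
\int_X\mathfrak e\le CI,\qquad\text{where}\quad\mathfrak e=|\nabla'\psi|^2+\frac{\psi^2H(\gamma)}{h^2}.
\end{equation}

\noindent\textbf{Step 3: good points.}
Since $X$ may have small holes and many sheets, we work with segments instead of discs. Let $L_i(y)$, $i=1,2$, be the segment in $X$ centred at $y$, parallel to the $x_i$-axis, of length $20h(y)$. Let $G_0$ be the set of $y$ such that $\psi(y)\ne0$, $g(y)-f(y)\le(1+\eta)h(y)$, both segments exist, and along them
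\begin{equation}\label{eq:good}
|\psi-\psi(y)|<\tfrac12|\psi(y)|,\qquad|a-a(y)|+|b-b(y)|<\eta h(y).
\end{equation}
For $j=1,2$, let $G_j$ be the set of $y\in G_0$ for which both sets $L_i(y)\setminus G_{j-1}$ have length less than $\eta h(y)$. We claim that
\begin{equation}\label{eq:bad}
\int_{X\setminus G_j}\frac{\psi^2}{h^2}\le CI,\qquad j=0,1,2.
\end{equation}

Suppose that $\psi(y)\ne0$ and that the requirement on the segments fails. A segment cannot leave $X$ while \eqref{eq:good} holds, because $\supp\psi$ is compact. So there is a coordinate segment $L$ issuing from $y$, of length at most $10h(y)$, at whose end \eqref{eq:good} fails for the first time. For a.e.\ such $y$, either $\int_L|\nabla'\psi|^2\ge\psi(y)^2/(40h(y))$ or $\int_L\gamma\ge\eta h(y)$. In the latter case, discarding the set $\{\gamma\le\eta/20\}$ gives $\int_LH(\gamma)\ge\eta^2h(y)/40$. In both cases
\[
\frac{\psi(y)^2}{h(y)^2}\le\frac C{h(y)}\int_L\mathfrak e .
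\]
We integrate in $y$, using Fubini's theorem along the coordinate lines of $X$ and the fact that $h$ is comparable to $h(y)$ on $L$. By \eqref{eq:approx} and \eqref{eq:cost}, this gives \eqref{eq:bad} for $j=0$.

If $y\in G_0\setminus G_j$, then \eqref{eq:good} gives, for some $i$,
\[
\frac{\psi(y)^2}{h(y)^2}\le\frac C{h(y)}\int_{L_i(y)\setminus G_{j-1}}\frac{\psi^2}{h^2}.
\]
The same integration proves \eqref{eq:bad} for $j=1$, and then for $j=2$.

\smallskip
\noindent\textbf{Step 4: the walls are flat around a good point.}
Fix $y_0\in G_2$, and let $x_0,h_0,m_0$ be the values of $x,h,m$ at $y_0$. Consider the segments $L_2(y)$ with $y\in L_1(y_0)\cap G_1$, and $L_1(y)$ with $y\in L_2(y_0)\cap G_1$. Their projections form a grid of mesh at most $\eta h_0$ over the disc $|x-x_0|\le8h_0$. By \eqref{eq:good} and $|\nabla'w|\le\eta$, on all these segments $g_k$ and $f_k$ are within $24\eta h_0$ of $m_0+h_0/2$ and $m_0-h_0/2$, respectively. So $\Omega$ contains all points over the grid with $|z-m_0|\le(\frac12-25\eta)h_0$. We claim that
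\begin{equation}\label{eq:box}
\{|x-x_0|\le7h_0,\ |z-m_0|\le(\tfrac12-30\eta)h_0\}\subset\Omega .
\end{equation}

Assume that this set contains a point $q\notin\Omega$. Let $K$ be the closed column over the grid cell containing $x(q)$, cut off by $|z-z(q)|\le3\eta h_0$. Put
\[
\phi=|x-x(q)|^2-\tfrac12(z-z(q))^2 .
\]
The sides of $K$ lie in $\Omega$, the function $\phi$ is negative on its top and bottom, and $\phi(q)=0$. So the maximum of $\phi$ on $K\setminus\Omega$ is attained at an interior point $q'$ of $K$. As $\Delta\phi>0$, we must have $q'\in\p\Omega$, and then $\p_\nu\phi(q')\le0$. But the trace of $\nabla^2\phi$ on any plane is at least $1$, so
\[
\Delta_{\p\Omega}\phi(q')\ge1-(\kappa_1+\kappa_2)\p_\nu\phi(q')>0 .
\]
This is impossible at a maximum, and \eqref{eq:box} follows.

In particular $h_0\le3R$. At the points of $G_0$ on our segments we thus have $g-f\le(1+\eta)h<4R$, so that $f$ and $g$ are not truncated there. These points project to an $O(\eta h_0)$-dense subset of the disc. Hence every point with $|x-x_0|\le7h_0$ and $z=m_0\pm h_0/2$ lies within $O(\eta h_0)$ of $\p\Omega$.

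Combining this with \eqref{eq:box}, we see that in the cylinder $|x-x_0|\le5h_0$, $|z-m_0|\le\frac25h_0$,
\[
d=\tfrac12h_0-|z-m_0|+O(\eta h_0),
\]
and all directions in $\Pi$ are within $O(\sqrt\eta)$ of $\pm e$. They point upwards above a strip $|z-m_0|\le O(\eta h_0)$, and downwards below it. By connectedness, for small $\eta$ each vertical segment of the cylinder meets $S_e$. By Lemma \ref{lem:struct}(i) it does so once, and the intersection points form a Lipschitz graph. Thus there is $p_0\in S_e$ with
\begin{equation}\label{eq:p0}
x(p_0)=x_0,\qquad|h_0-2d(p_0)|+|m_0-z(p_0)|=O(\eta h_0),\qquad\ell(p_0)\ge5h_0 .
\end{equation}

\noindent\textbf{Step 5: transfer of the mass.}
The pairs $(y,p)$ with $y$ near $\supp\psi$, $p\in S_e$ and $x(y)=x(p)$ form a flat surface with local coordinate $x$. On it define
\[
\Theta(y,p)=\zeta\bigg(5\,\frac{|h(y)-2d(p)|+|m(y)-z(p)|}{d(p)}\bigg)\bigg(1-\zeta\Big(\frac{\ell(p)}{8d(p)}\Big)\bigg).
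\]
By Lemma \ref{lem:struct}(i), for each $y$ there is at most one $p$ with $\Theta(y,p)\ne0$. For such pairs $h(y)$ and $d(p)$ are comparable, and $|\nabla'\Theta|\le C(1+\gamma)/h$. If $y\in G_2$ and $\eta$ is small, \eqref{eq:p0} shows that such a $p$ exists and that $\Theta=1$ near $(y,p)$.

Summing over the finitely many $y\in\supp\psi$ above $x(p)$, define on $S_e$
\[
\varrho(p)=\sum_y\psi^2\Theta^2,\qquad F_1(p)=\sum_y|\nabla'\psi|^2\Theta^2,\qquad F_2(p)=\sum_y\psi^2\Theta|\nabla'\Theta| .
\]
These functions vanish outside a compact subset of $\{\ell\ge4d\}$. The function $\varrho$ is Lipschitz, with $|\nabla'\varrho|\le2\sqrt{\varrho F_1}+2F_2$. Since $\gamma\le1+H(\gamma)$, \eqref{eq:cost} and \eqref{eq:bad} give
\begin{equation}\label{eq:push}
\int_{S_e}\Big(F_1+\frac{F_2}d\Big)\le I+C\int_{X\setminus G_2}\frac{\psi^2(1+\gamma)}{h^2}\le CI,\qquad
\int_X\psi^2\le\int_{S_e}\varrho+CR^2I .
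\end{equation}

\noindent\textbf{Step 6: smoothing.}
Suppose that $\ell(p)>2d(p)$. Denote by $\langle\cdot\rangle$ the mean over the flat disc of radius $d=d(p)$ about $p$. Put $\mu=\langle\varrho\rangle$ and $s=\langle|\varrho-\mu|^2\rangle^{1/2}$. The planar Sobolev--Poincar\'e inequality gives
\[
s\le Cd\,\langle|\nabla'\varrho|\rangle\le Cd\big(\sqrt{\mu\langle F_1\rangle}+\langle F_2\rangle\big).
\]
Distinguishing which of the last two terms is larger, we obtain
\begin{equation}\label{eq:osc}
\langle|\sqrt\varrho-\sqrt\mu|^2\rangle\le\min(s,s^2/\mu)\le C\big(d^2\langle F_1\rangle+d\langle F_2\rangle\big).
\end{equation}
Let $\vartheta$ be a smooth probability density supported in the unit disc. Set
\[
\Psi(p)=\int\sqrt{\varrho(p+d(p)\xi)}\,\vartheta(\xi)\,d\xi\quad\text{if }\ell(p)>2d(p),
\]
the translation being taken in the flat disc, and $\Psi(p)=0$ otherwise. As $|\nabla'd|\le2\eps$, $\Psi$ vanishes where $\ell<\frac52d$, so $\Psi\in\Lip_c(S_e)$. Both $d^2|\nabla'\Psi(p)|^2$ and $|\Psi(p)-\sqrt\mu|^2$ are bounded by $C$ times the left-hand side of \eqref{eq:osc}.

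For $F\ge0$ supported in $\{\ell\ge4d\}$, Fubini's theorem shows that $\int_{\{\ell>2d\}}\langle F\rangle$ is comparable to $\int_{S_e}F$. Hence \eqref{eq:push} gives $\int_{S_e}|\nabla'\Psi|^2\le CI$ and $\int_{S_e}\varrho\le C\int_{S_e}\Psi^2+CR^2I$. The second inequality in \eqref{eq:push} completes the proof.
\end{proof}

\section{The bottom of the spectrum and the essential spectrum}\label{sec:final}

\begin{rem}\label{rem:local}
Inequality \eqref{eq:gaffney} and Propositions \ref{prop:lift}, \ref{prop:reduce}, \ref{prop:tofilm} and \ref{prop:fromfilm} are local. Suppose that $d\le R$ in the $10^3R$-neighbourhood of the support of the given field or function. All the balls and segments used in the proofs lie in this neighbourhood, and so do the fields, functions and films constructed. The bound on $d$, the $C^2$ regularity and the mean-convexity are therefore needed only there.
\end{rem}

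\begin{proof}[Proof of Theorem \ref{thm:films}]
\textbf{Step 1: proof of (i).}
Let $R=\sup d$. Planar discs in inscribed balls show that $\Lambda(\Omega)\le C/R^2$. If $R=+\infty$, then $\Lambda(\Omega)=0=\inf\sigma(\cM)$ by Lemma \ref{lem:dir}. Let then $R<+\infty$. Proposition \ref{prop:reduce} with $\tau=2R$, and Proposition \ref{prop:tofilm} applied to the components of $\Psi_e$, give
\begin{equation}\label{eq:main}
\norm E^2\le C\big(\Lambda(\Omega)^{-1}+R^2\big)\norm{\nabla E}^2,\qquad E\in\cD,
\end{equation}
whenever $\Lambda(\Omega)>0$. By density and \eqref{eq:gaffney}, $\Lambda(\Omega)\le C\inf\sigma(\cM)$.

Conversely, let $\mu>\Lambda(\Omega)$, and let $c_1$ be a small absolute constant. If $\mu R^2\ge c_1$, Lemma \ref{lem:dir} gives $\inf\sigma(\cM)\le C\mu$. If $\mu R^2<c_1$, take a film with $\la_1(\Sigma)<\mu$. After normalisation, Proposition \ref{prop:fromfilm} gives $\Psi\in\Lip_c(S_e)$ with $\int\Psi^2=1$ and $\int|\nabla'\Psi|^2\le C\mu$. Proposition \ref{prop:lift} turns it into a field with
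\begin{equation}\label{eq:test}
c\le\norm{PE}\le\norm E\le C,\qquad\norm{\curl PE}^2\le C\mu .
\end{equation}
Again $\inf\sigma(\cM)\le C\mu$.

\smallskip
\noindent\textbf{Step 2: the inequalities in (ii).}
If $\Omega$ is bounded, then $\Lambda_\infty(\Omega)=+\infty$, and $\sigma_e(\cM)=\emptyset$ by the compactness theorem of Weck and Weber \cite{Wk,Wb}. Otherwise let $R_\infty=\limsup_{|p|\to\infty}d(p)$. Planar discs in balls escaping to infinity give $\Lambda_\infty(\Omega)\le C/R_\infty^2$. Solenoidal fields supported in the same balls give $\inf\sigma_e(\cM)\le C/R_\infty^2$, as in \cite[Section 4]{FM1}. We may thus assume $R_\infty<+\infty$.

Suppose that $\la_0=\inf\sigma_e(\cM)$ is finite. A Weyl sequence at $\la_0$ tends to zero in $L^2$ on bounded sets, again by \cite{Wk,Wb}. Multiplying it by a cut-off function and using \eqref{eq:gaffney}, we obtain normal $C^1$ fields $E_n$, with bounded supports escaping to infinity, such that
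\begin{equation}\label{eq:zhislin}
\norm{E_n}=1,\qquad\limsup_{n\to\infty}\norm{\nabla E_n}^2\le\la_0 .
\end{equation}
Fix $R>R_\infty$ and $T>0$. By Remark \ref{rem:local}, for large $n$ the field $E_n$ satisfies \eqref{eq:main} with $\Lambda(\Omega\setminus\overline{B(0,T)})$ in place of $\Lambda(\Omega)$. Letting $n\to\infty$, $T\to\infty$ and $R\downarrow R_\infty$, we find $\Lambda_\infty(\Omega)\le C\la_0$.

For the opposite bound, we may assume that $\Lambda_\infty(\Omega)$ is finite and $\Lambda_\infty(\Omega)R_\infty^2<c_1$. Take $\mu>\Lambda_\infty(\Omega)$ and $R>R_\infty$ with $\mu R^2<c_1$. Outside every ball there is a film with $\la_1(\Sigma)<\mu$. By Remark \ref{rem:local}, we get fields satisfying \eqref{eq:test} whose supports escape to infinity. Their projections tend weakly to zero, so $\inf\sigma_e(\cM)\le C\mu$. Letting $\mu\downarrow\Lambda_\infty(\Omega)$ proves the inequalities, and with them the criterion for $\sigma_e(\cM)=\emptyset$.

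\smallskip
\noindent\textbf{Step 3: if $0\in\sigma_e(\cM)$, then $\sigma_e(\cM)=[0,+\infty)$.}
Now \eqref{eq:zhislin} holds with $\la_0=0$; its derivation did not use $R_\infty<+\infty$. Given $s>0$, take finitely many smooth $\chi_i$ on $\mathbb S^2$, supported in caps of radius $s$, with $\sum\chi_i^2=1$. The maps $v\mapsto\chi_i(v/|v|)v$ are Lipschitz and preserve the boundary condition. Applying a suitable one to $E_n$, with $n$ large, and normalising, we find a normal $H^1$ field $F$ and $e\in\mathbb S^2$ such that
\[
\norm F=1,\qquad\norm{\nabla F}\le s,\qquad|F\times e|\le s|F| .
\]
Let $\la>0$, choose $k\perp e$ with $|k|^2=\la$, and put $U=\exp(\mathrm ik\cdot p)F$. Then, in $L^2$ and with constants depending on $\la$,
\[
\curl U=\mathrm ik\times U+O(s),\qquad\curl(\mathrm ik\times U)=\la U+O(s).
\]
Integrating by parts, we get for every complex $G\in X_{N0}(\Omega)$
\[
(\curl PU,\curl G)-\la(PU,G)=O(s)\big(\norm G+\norm{\curl G}\big).
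\]
Since $\norm{\curl U}^2=\la+O(s)$, the choice $G=PU$ gives $\norm{PU}=1+O(s)$. If $\la$ were in the resolvent set, the choice $G=(\cM-\la)^{-1}PU$ would give $\norm{PU}=O(s)$, a contradiction for small $s$. Hence $\sigma(\cM)=[0,+\infty)$, and this interval is all essential spectrum.
\end{proof}

\begin{example}[Horns with arbitrary cross-section]\label{ex:horn}
Let $\Omega$ be eventually mean-convex and contained in $\{|x|<\rho(z),\ z>1\}$, where $\rho$ decreases to zero. On every minimal surface $\Delta_\Sigma|x|^2\ge2$. Testing with $\psi^2$ shows that $\la_1(\Sigma)\ge1/(4\rho_0^2)$ whenever $\Sigma\subset\{|x|<\rho_0\}$. So $\Lambda_\infty(\Omega)=+\infty$ and $\sigma_e(\cM)=\emptyset$, whatever the shape of the sections. For circular sections and $C^2$ profiles this recovers the discreteness proved in \cite[Theorem 1.1]{FM1}.
\end{example}

\begin{example}[Films with holes are needed]
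For small $a>0$ choose a smooth nonincreasing function $m$ with $m=a$ on $[a,\frac18]$ and $m=0$ on $[\frac14,\infty)$. With $s=\dist(x,\mathbb Z^2)$, define
\[
u(s)=\int_a^s\frac{m(t)\,dt}{\sqrt{t^2-m(t)^2}},\qquad\Omega_a=\{(x,z):s>a,\ |z|<u(s)\}.
\]
This is a slab of thickness $O(a\log(1/a))$, whose faces are joined by catenoidal posts. It is mean-convex, because $\kappa_1+\kappa_2=-m'(s)/s$, and it contains no planar disc of radius $1$. However, the perforated plane $\{z=0,\ s>a\}$ is a film. Testing it with $\min\{\log(s/a),\log(1/(4a))\}$, multiplied by distant and slowly varying cut-off functions, gives
\[
\inf\sigma_e(\cM)\le C\Lambda_\infty(\Omega_a)\le\frac C{\log(1/a)} .
\]
Thus the size of the inscribed balls or planar discs does not determine the bottom of the spectrum.
\end{example}

\begin{rem}
The curvature assumption cannot be removed. The perforated horn $\{\frac12\exp(-z)<|x|<\exp(-z),\ z>1\}$ has $\Lambda_\infty=+\infty$, by the computation in Example \ref{ex:horn}, whereas $\sigma_e(\cM)=[0,+\infty)$ by \cite[Theorem 1.2]{FM1}. We also note that, when $0<\Lambda_\infty(\Omega)<+\infty$, Theorem \ref{thm:films} locates the bottom of $\sigma_e(\cM)$ only up to a constant factor, and does not describe its gaps.
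\end{rem}

\end{document}
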